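\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,latexsym}
\title[Birational rigidity is undecidable]
{Birational rigidity of Mori fibrations is undecidable.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{definition}[theorem]{\sc Definition}
\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\AF}{{\mathbb A}}
\newcommand{\ZA}{{\mathbb Z}}
\newcommand{\QA}{{\mathbb Q}}
\newcommand{\CA}{{\mathbb C}}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}
\begin{abstract}
We prove that in every sufficiently large dimension no algorithm decides
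whether a Mori fibration is birationally rigid, or whether it is birationally
superrigid. This holds already for rationally connected fibrations over a
surface, given by equations with algebraic coefficients. The main step is to
attach to a projective scheme over a nonclosed field a Fano variety that is
rigid exactly when the scheme has no rational points.
\end{abstract}
\maketitle

Since the work of V.A.Iskovskikh and Yu.I.Manin (\cite{IM}), many Mori
fibrations have been shown to be birationally rigid. The known sufficient
conditions are numerical or local: V.G.Sarkisov's condition on the discriminant
of a conic bundle (\cite{Sa}), and A.V.Pukhlikov's conditions for del Pezzo
fibrations (\cite{Pu1}) and for fibrations of higher dimension (\cite{Pu3},
\cite{Pu4}). It is an old problem to find a condition that is also necessary.
V.V.Shokurov asked in 1998 for a criterion of rigidity for Mori fibrations
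(see \cite{Gr}), and A.Corti and M.Reid asked for a description of the set of
Mori structures of a fibration in terms of its biregular geometry (\cite{CR}).
Conjectural answers for certain threefolds are discussed in \cite{Gr} and
\cite{BCZ}.

Little is known in general. Superrigidity is a constructible condition in
families of Fano varieties (\cite{SC}, corollary 7.8). On the negative side,
rigidity is not an open condition (\cite{CG}), and superrigidity is not locally
closed (\cite{Zhu}). These results leave open whether rigidity of a given Mori
fibration can be tested by a finite procedure.

We show that it cannot (theorem \ref{main_th}). Thus no criterion that can be
checked from the equations is valid for all Mori fibrations. The proof rests on
a statement about nonclosed fields (theorem \ref{fano_th}): the existence of a
rational point on a projective scheme is equivalent to the nonrigidity of a
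certain Fano variety. This variety is a double cover of a cone over a twisted
form of $(\PP^1)^N$.

Several of the tools have been used before. The Diophantine part is a
projective variant of the argument of K.H.Kim and F.W.Roush (\cite{KR}, see also
\cite{Ei}). The use of log canonical thresholds of fibers to exclude maximal
singularities is due to Pukhlikov (\cite{Pu2}, \cite{Pu4}). Excluding a maximal
center by means of a conjugate one, and producing a new Mori structure from an
adjoint class that is not pseudoeffective, are arguments that occur for del
Pezzo fibrations in \cite{Gr}. The birational map from a pointed form of
$(\PP^1)^N$ to $\PP^N$ is used in \cite{KP}.

\section{Preliminary.}
\label{sec1}

All fields have characteristic 0, and varieties are geometrically integral.
Class groups, Picard numbers and $\QA$-factoriality refer to the ground field,
which need not be algebraically closed.

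\begin{definition}
A Mori fibration is a morphism $\phi:V\to S$ of normal projective varieties
with $\phi_*{\mc O}_V={\mc O}_S$ and $\dim S<\dim V$, such that $V$ is
$\QA$-factorial and terminal, $-K_V$ is relatively ample, and the relative
Picard number is 1. If $S$ is a point, we call $V$ a Fano variety.
\end{definition}

\begin{definition}
A birational map of Mori fibrations is square if it induces a birational map of
the bases and an isomorphism of the generic fibers. A Mori fibration $V/S$ is
rigid if it has a square map to every Mori fibration birational to $V$. It is
superrigid if all birational maps from $V$ to Mori fibrations are square.
\end{definition}

Other definitions of rigidity are in use, for instance that all birational maps
to Mori fibrations are fiberwise. Our results hold for any notion that follows
from superrigidity and implies that the dimension of the base is the same for
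all Mori structures.

A linear system is {\it mobile} if it has no fixed components, and {\it free}
if it has no base points. We use the same letter for a mobile system and its
class, and write ${\mc M}_W$ for the strict transform of ${\mc M}$ on a model
$W$. Let $A_X(E)$ be the log discrepancy of a prime divisor $E$ over $X$. For
mobile systems ${\mc M}_i$ and rational $\lambda_i\ge0$, the pair
$(X,\sum\lambda_i{\mc M}_i)$ is {\it canonical} if
$A_X(E)-\sum\lambda_i\ord_E{\mc M}_i\ge1$ for all $E$. This property does not
change under extension of the ground field.

We need the following known facts.

\begin{proposition}
\label{known}
(i) Let $X$ be a $\QA$-factorial projective variety with
$K_X+\sum\lambda_i{\mc M}_i\sim_{\QA}0$. This pair is canonical iff
$K_W+\sum\lambda_i{\mc M}_{i,W}$ is $\QA$-linearly equivalent to an effective
divisor for every resolution $W\to X$. It is enough to consider the $W$ that
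dominate a given model.

\noindent (ii) If $F$ is a Fano variety and $(F,\frac1n{\mc M})$ is canonical
for every $n\ge1$ and every mobile ${\mc M}\subset|-nK_F|$, then $F$ is
superrigid.

\noindent (iii) Let $X$ be smooth over an algebraically closed field, and let
$\Gamma$ be the center of a divisor that violates canonicity of
$(X,\frac1n{\mc M})$. Then $\mult_\Gamma{\mc M}>n$. If $\Gamma$ has codimension
at least 3, then $\mult_\Gamma(M_1\cdot M_2)>4n^2$ for general
$M_1,M_2\in{\mc M}$.

\noindent (iv) Let $S$ be a normal Cartier divisor on a normal Gorenstein
variety $X$, and $D$ an effective $\QA$-Cartier divisor whose support does not
contain $S$. If $(S,D|_S)$ is log canonical, then $(X,S+D)$ is log canonical
near $S$.

\noindent (v) Let $W\to S$ be a surjective morphism of smooth projective
varieties with connected fibers. If the canonical class of the geometric generic
fiber is not pseudoeffective, then $W$ is birational to a Mori fibration whose
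base dominates $S$.

\noindent (vi) Let $\rho:T\to S$ be a surjective morphism of smooth complex
projective varieties, and $\Delta$ a nonnegative rational combination of free
divisors. If $K_T+\Delta$ is $\QA$-linearly equivalent to an effective divisor
on the generic fiber, then $K_T-\rho^*K_S+\Delta$ is pseudoeffective.
\end{proposition}

In (i), the class in question is represented by the exceptional divisor whose
coefficients are the discrepancies of the pair, and no other exceptional or
effective divisor can represent it. Statement (ii) is the Noether--Fano
inequality (\cite{Co}, theorem 4.2, or \cite{Ch}, theorem 1.4.1); its proof does
not require the field to be closed. For (iii) see \cite{Pu3}, chapter 2.
Statement (iv) is inversion of adjunction (\cite{Ka}). Statement (v) is
\cite{BCHM}, corollary 1.3.3 (see \cite{Pr} for nonclosed fields), and (vi) is a
special case of \cite{BP}, theorem 0.1.

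Kim and Roush showed that Hilbert's tenth problem over $\CA(s,t)$ is
undecidable. We need this for projective schemes, so we include a proof.

\begin{proposition}
\label{dioph}
Let $\Omega\subset\ZA$ be a recursively enumerable set. There are an integer
$m\ge1$ and an algorithm that assigns to each $a\in\ZA$ an intersection of
quadrics $Z_a\subset\PP^m$, defined over $\QA(s,t)$, such that $Z_a$ has a point
over $\CA(s,t)$ iff $a\in\Omega$.
\end{proposition}
\noindent{\sc Proof.} By Matiyasevich's theorem (\cite{Ma}), there is a finite
system of equations of the forms $n_i=1$, $n_i+n_j=n_l$, $n_in_j=n_l$ that has
an integer solution with $n_0=a$ iff $a\in\Omega$.

Let $C$ be the elliptic curve $y^2=x^3+x+1$. Its $j$-invariant $6912/31$ is not
an integer, so $C$ has no complex multiplication. Let $p_1,p_2:C\times C\to C$
be the projections. Put $s=x\circ p_1$, $t=x\circ p_2$, $k=\CA(s,t)$ and
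$\tilde k=\CA(C\times C)$. Then
$C(\tilde k)=\ZA p_1\oplus\ZA p_2\oplus C(\CA)$, and the Galois group of
$\tilde k/k$ acts by changing the signs of $p_1$ and $p_2$. Let $C_1$ and $C_2$
be the quadratic twists of $C$ by $s^3+s+1$ and $t^3+t+1$. Inside $C(\tilde k)$
we get
$$
C_1(k)=\ZA p_1\oplus C[2],\qquad C_2(k)=\ZA p_2\oplus C[2].
$$

The function $\psi=x/(x+1)$ equals 1 at the origin of $C$ and has a simple zero
at $P=(0,1)$. So $\psi\circ\alpha\in\tilde k^*$ for every homomorphism
$\alpha:C\times C\to C$. For two homomorphisms $\alpha,\beta$ we claim that the
conic
\begin{equation}
\label{conic}
(\psi\circ\alpha)\,u_1^2+(\psi\circ\beta)\,u_2^2=u_0^2
\end{equation}
has a $\tilde k$-point iff $\alpha$ and $\beta$ are linearly dependent over
$\ZA$. If they are dependent, both factor through one nonzero homomorphism
$C\times C\to C$. Then the conic is defined over a copy of $\CA(C)$, and Tsen's
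theorem gives a point. If they are independent, $(\alpha,\beta)$ is an isogeny,
hence \'etale. At a preimage of $(P,P)$ the two coefficients in (\ref{conic})
are local coordinates, and the conic has no point over the field of iterated
Laurent series in these coordinates.

Regard $\psi$ as a morphism to $\PP^1$ and clear denominators in (\ref{conic}).
We obtain a closed subscheme of $C\times C\times\PP^2$. Its Weil restriction
from $\tilde k$ to $k$ is projective over the Weil restriction of $C\times C$.
The fiber over a pair of homomorphisms has a $k$-point iff they are dependent.

For each unknown $n_i$ take a variable point $(Q_i,Q_i')\in C_1\times C_2$. For
a $k$-point write $2Q_i=2n_ip_1$ and $2Q_i'=2n_i'p_2$. The equations $n_i=1$ and
$n_i+n_j=n_l$ become closed conditions on these points. The equality $n_i=n_i'$
says that $2Q_i+2Q_i'$ and $2p_1+2p_2$ are dependent. The equality
$n_in_j'=n_l$ says that $2Q_l+2Q_j'$ and $2Q_i+2p_2$ are dependent. Imposing all
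these conditions by fiber products, we get a projective scheme $Z$, defined over
$\QA(s,t)$, with a morphism $2Q_0:Z\to C_1$. Its fiber $Z_a$ over $2ap_1$ has a
$k$-point iff $a\in\Omega$.

The schemes $Z_a$ are cut out in a fixed projective space by computable
equations of bounded degree. A fixed Veronese embedding makes all of them
intersections of quadrics. \qed

\section{The main result.}
\label{sec2}

Varieties are given to an algorithm by equations with algebraic coefficients.
Their rigidity is understood over $\CA$.

\begin{theorem}
\label{main_th}
Let $\Omega\subset\ZA$ be a recursively enumerable set. For every sufficiently
large $q$ there is an algorithm that assigns to each $a\in\ZA$ a Mori fibration
$V_a\to S_a$, defined over $\overline{\QA}$, such that $V_a$ is rationally
connected, $\dim V_a=q$, $\dim S_a=2$, and the following holds.

\noindent (i) If $a\notin\Omega$, then $V_a/S_a$ is superrigid.

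\noindent (ii) If $a\in\Omega$, then $V_a$ is birational to a Mori fibration
with base of dimension at least 3.

In particular, rigidity and superrigidity of Mori fibrations are undecidable in
every sufficiently large dimension.
\end{theorem}

The last assertion follows by taking $\Omega$ nonrecursive. The generic fiber of
$V_a/S_a$ comes from the next theorem.

\begin{theorem}
\label{fano_th}
Let $Z\subset\PP^m$, $m\ge1$, be an intersection of quadrics over a field $k$,
and let $k'/k$ be a field extension of degree $N\ge6m+4$. For every sufficiently
large $d$ there is a Fano variety $F$ over $k$ of dimension $N+d$, with
$\Cl F=\ZA[-K_F]$, such that the following holds.

\noindent (i) If $Z(k)=\emptyset$, then $F$ is superrigid.

\noindent (ii) If $Z(k)\ne\emptyset$, then $F$ is birational to a Mori fibration
with base of positive dimension.
\end{theorem}

We first encode $Z$ in a mobile linear system on a form of $(\PP^1)^N$. We then
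realize this system as the moduli part of a fibration into Calabi--Yau double
spaces, and show that the adjoint classes of the total space are controlled by
those of the base.

\medskip
\noindent{\bf Products of lines.}

\begin{lemma}
\label{lines}
Let $Y=(\PP^1)^N$ over an algebraically closed field, $H$ the class of
multidegree $(1,\dots,1)$, $n\ge1$, and $0\le\lambda\le\frac1n$.

\noindent (i) If $D$ is an effective $\QA$-divisor of multidegree
$(d_1,\dots,d_N)$ with all $d_i\le1$, then $(Y,D)$ is log canonical.

\noindent (ii) If ${\mc B}\subset|nH|$ is mobile, then $(Y,\lambda{\mc B})$ is
canonical.

\noindent (iii) Let $D\in|nH|$, $x\in Y$, and let $I\subset{\mathfrak m}_x$ be
an ideal containing $N-e$ functions with independent differentials at $x$. If
$\lambda\mult_xD\le N-e-2$, then $A_Y(E)\ge\lambda\ord_ED+2\ord_EI$ for every
$E$ whose center contains $x$.

\noindent (iv) If $D\in|nH|$ and the points $x,x'$ have at most $e$ equal
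coordinates, then $\mult_xD+\mult_{x'}D\le n(N+e)$.
\end{lemma}
\noindent{\sc Proof.} (i) Let $S$ be any fiber of the first projection. Write
$D=bS+D'$, where $S$ is not a component of $D'$. Then $b\le1$. By induction on
$N$ the pair $(S,D'|_S)$ is log canonical, and proposition \ref{known}, (iv),
applies.

(ii) Suppose the center of $E$ lies in a fiber $S$ of the first projection.
Choose $D\in{\mc B}$ not containing $S$. As in (i), the pair $(Y,S+\lambda D)$
is log canonical near $S$, so $A_Y(E)-\lambda\ord_ED\ge\ord_ES\ge1$. If the
center dominates the first factor, restrict to the geometric generic fiber and
use induction on $N$.

(iii) Take $x$ as the origin of affine coordinates $x_1,\dots,x_N$. Then $D$ is
given by a polynomial $f$ of degree at most $n$ in each variable. Give the
variables general positive integer weights with ratios close to 1. The part of
$f$ of lowest weight is then a monomial $\prod x_i^{a_i}$ with
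$\sum a_i=\mult_xD$. By Gaussian elimination, there are a set $J$ of $N-e$
indices and polynomials $g_i\in I$, $i\in J$, whose parts of lowest weight are
the $x_i$. Since
$$
\sum_{i\in J}(1-\lambda a_i)\ge N-e-\lambda\mult_xD\ge2,
$$
we can choose rational $b_i\in[0,1-\lambda a_i]$, $i\in J$, with sum 2. The
one-parameter group defined by the weights degenerates
$\lambda D+\sum b_i\{g_i=0\}$ to a sum of coordinate hyperplanes with
coefficients at most 1. By semicontinuity of log canonical thresholds
(\cite{DK}), the former divisor is log canonical at $x$. This gives the
inequality.

(iv) Choose coordinates so that $x=0$ and each coordinate of $x'$ is $0$ or
$\infty$. Let $\prod x_i^{a_i}$ be any monomial of $f$. Then
$\mult_xD\le\sum a_i$ and
$$
\mult_{x'}D\le\sum_{x_i'=0}a_i+\sum_{x_i'=\infty}(n-a_i).
$$
Add the two inequalities. \qed

\medskip

Now let $Z$, $k'$ and $N$ be as in theorem \ref{fano_th}. From here on $Y$ is
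the Weil restriction of $\PP^1$ from $k'$ to $k$. It is a $k$-rational form of
$(\PP^1)^N$, and the Galois group permutes the factors transitively. So
$\Pic Y=\ZA H$, where $H$ is the norm of ${\mc O}(1)$, and $K_Y\sim-2H$.

\begin{proposition}
\label{encode}
There is a mobile system ${\mc L}\subset|H|$, defined over $k$, with the
following properties. Let ${\mc B}\subset|nH|$, $n\ge1$, be any mobile system
defined over $k$.

\noindent (i) The pair $(Y,{\mc L}+\lambda{\mc B})$ is canonical for all small
$\lambda>0$.

\noindent (ii) If $Z(k)=\emptyset$, then $(Y,{\mc L}+\frac1n{\mc B})$ is
canonical.

\noindent (iii) If $Z(k)\ne\emptyset$, then ${\mc L}$ has a base point in
$Y(k)$.
\end{proposition}
\noindent{\sc Proof.} Write $k'=k(\theta)$, and let $\theta_1,\dots,\theta_N$ be
the conjugates of $\theta$. They index the factors of $Y_{\bar k}$. For a vector
$z=(z_0,\dots,z_m)$ put $p_z(u)=\sum z_ju^j$. For a point $x\in Y(\bar k)$ with
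coordinates $(x_{i0}:x_{i1})$ consider the $N$ linear forms in $z$
$$
l_i(x;z)=x_{i0}\,p_z(\theta_i+1)-x_{i1}\,p_z(\theta_i).
$$
We claim that
\begin{equation}
\label{rank}
\text{any $2m+1$ of the forms $l_i(x;\cdot)$ have rank at least $m$.}
\end{equation}
Indeed, if they vanish on nonzero vectors $z$ and $z'$, then the polynomial
$p_z(u+1)p_{z'}(u)-p_z(u)p_{z'}(u+1)$ has $2m+1$ roots and degree at most $2m$.
So the rational function $p_z/p_{z'}$ is periodic, hence constant.

Let $\Sigma\subset Y$ be the set of $x$ for which all the $l_i(x;\cdot)$ vanish
at some point of $Z$. It is closed and defined over $k$. By (\ref{rank}), this
point $z(x)\in Z(\bar k)$ is unique, and the map $x\mapsto z(x)$ commutes with
the Galois action. Also by (\ref{rank}), if $z(x)\ne z(x')$, then $x$ and $x'$
have at most $2m$ equal coordinates. We define ${\mc L}$ as the system of all
members of $|H|$ that contain $\Sigma$.

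Let us find the base locus of ${\mc L}$. For a set $J$ of $m$ indices, let
$z_J(x)$ be the vector of signed maximal minors of the forms $l_j(x;\cdot)$,
$j\in J$. It is multilinear in the coordinates with indices in $J$. Consider the
multilinear forms
$$
l_i(x;z_J(x))\quad(i\notin J),\qquad
Q(z_J(x),z_{J'}(x))\quad(J\cap J'=\emptyset),
$$
where $Q$ runs over the symmetric bilinear forms of the quadrics defining $Z$.
They vanish on $\Sigma$, because there $z_J(x)$ is a multiple of $z(x)$.
Multiplied by arbitrary multilinear forms in the remaining coordinates, they
give sections of ${\mc L}$ over $\bar k$. Conversely, suppose that they all
vanish at $x$. As $N\ge2(2m+1)$, there are disjoint $J,J'$ with $z_J(x)\ne0$ and
$z_{J'}(x)\ne0$. Both vectors are annihilated by all the $l_i(x;\cdot)$. So they
are proportional and define a point of $Z$. Thus the base locus is $\Sigma$.

Fix $x\in\Sigma$, put $z=z(x)$, and choose $J$ with $z_J(x)\ne0$. There are at
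least $N-2m$ indices $i\notin J$ with $p_z(\theta_i)\ne0$. For each of them the
form $l_i(\cdot\,;z_J(\cdot))$ has nonzero derivative at $x$ along the $i$-th
factor, and it involves no other factor outside $J$. So the base ideal of
${\mc L}$ contains $N-2m$ functions with independent differentials at $x$. In
particular, ${\mc L}$ is mobile.

Let $\lambda\le\frac1n$, and suppose that a divisor $E$ over $Y_{\bar k}$
violates canonicity of $(Y,{\mc L}+\lambda{\mc B})$. By lemma \ref{lines}, (ii),
we have $\ord_E{\mc L}\ge1$. So the center of $E$ lies in $\Sigma$, and
$$
A_Y(E)<1+\ord_E{\mc L}+\lambda\ord_E{\mc B}
\le2\ord_E{\mc L}+\lambda\ord_E{\mc B}.
$$
By lemma \ref{lines}, (iii), every point $x$ of the center satisfies
\begin{equation}
\label{bigmult}
\lambda\mult_xD>N-2m-2\qquad\text{for all }D\in{\mc B}.
\end{equation}
Since $\mult_xD\le nN$, this is impossible for small $\lambda$. This proves (i).

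Now take $\lambda=\frac1n$, and suppose that the union $\Xi$ of the centers of
all such $E$ is nonempty. If $x,x'\in\Xi$ and $z(x)\ne z(x')$, then
(\ref{bigmult}) and lemma \ref{lines}, (iv), give $2(N-2m-2)<N+2m$. This
contradicts $N\ge6m+4$. Hence $z(\Xi)$ is a single point. As ${\mc B}$ is
defined over $k$, the set $\Xi$ is Galois invariant. So this point lies in
$Z(k)$, which proves (ii).

Finally, if $z\in Z(k)$, then $p_z(\theta)\ne0$, and
$(p_z(\theta):p_z(\theta+1))\in\PP^1(k')=Y(k)$ is a point of $\Sigma$. This
proves (iii). \qed

\medskip
\noindent{\bf Double spaces.}
Let $f(y_0,\dots,y_d)$ be a form of degree $2d+2$ over an algebraically closed
field, $d\ge8$. At a point $p$ of $\{f=0\}$ write $f=f_1+f_2+\dots$ in affine
coordinates. We call $f$ {\it regular} if at every such $p$ the restriction of
$f_2$ to the subspace $\{f_1=0\}$ has rank at least 4. The case $f_1=0$ is
allowed. Let $\gamma:G\to\PP^d$ be the double cover $w^2=f$, and $\xi$ the
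pullback of the hyperplane class. Statements like the following one are proved
for Fano double spaces in \cite{Pu2} and \cite{Pu4}.

\begin{lemma}
\label{double}
The forms that are not regular have codimension at least $\binom{d-3}{2}-d$. If
$f$ is regular, then the following holds for integers $n\ge1$ and $0\le c\le n$.

\noindent (i) $G$ is integral and normal, and $\Cl G=\ZA\xi$.

\noindent (ii) The pair $(G,\frac1nD)$ is log canonical for every $D\in|c\xi|$.

\noindent (iii) If $G$ is smooth and ${\mc M}\subset|c\xi|$ is mobile, then
$(G,\frac1n{\mc M})$ is canonical.
\end{lemma}
\noindent{\sc Proof.} Quadratic forms of rank at most 3 in $d-1$ or $d$
variables have codimension at least $\binom{d-3}{2}$, and $p$ depends on $d$
parameters. This gives the first claim.

(i) At a singular point of $\{f=0\}$, four partial derivatives of $f$ have
independent differentials. So the affine hypersurface $w^2=f$ in $\AF^{d+2}$ is
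regular in codimension 3. By Grothendieck's theorem (\cite{SGA2}, XI, 3.14), its
local ring at the vertex is factorial. Hence so is its graded coordinate ring.

(ii) By (i) and convexity, we may assume that $D$ is prime and $c=n$. Fix
$P\in G$ and put $p=\gamma(P)$. We consider three cases.

Suppose $f(p)\ne0$. Then $\gamma$ is \'etale at $P$. So it is enough to show
that $(\PP^d,\frac1n\gamma(D))$ is log canonical at $p$, where $\gamma(D)$ is
reduced of degree at most $2n$. By inversion of adjunction we may restrict to a
general plane through $p$, where we get a reduced curve $\Gamma$. Let
$\lambda<\frac1n$, and let $\ell$ be a general line in the plane. The class
$-(K_{\PP^2}+\lambda\Gamma+\ell)$ is ample, so the non-klt locus of
$(\PP^2,\lambda\Gamma+\ell)$ is connected (\cite{K+}, theorem 17.4). This locus
is the union of $\ell$ and a finite set, so it does not contain $p$. Now let
$\lambda$ tend to $\frac1n$.

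Suppose $p$ is a smooth point of $\{f=0\}$. Then $G$ is smooth at $P$. Let
$\Theta$ be the preimage of the tangent hyperplane at $p$; it is prime by (i).
The quadratic part of its equation at $P$ has rank at least 2, so a general
surface through $P$ cuts it in a node. This settles the case $D=\Theta$. If
$D\ne\Theta$, take a general line $\ell$ through $p$ in the tangent hyperplane.
The curve $\gamma^{-1}(\ell)$ has a double point at $P$ and no component in $D$.
So $2\mult_PD\le D\cdot\gamma^{-1}(\ell)=2n$, and the pair is log canonical
at $P$.

Suppose $p$ is a singular point of $\{f=0\}$. By inversion of adjunction we may
replace $G$ by the preimage of a general $\PP^3$ through $p$. It has an ordinary
double point at $P$. Blow up $P$, let $E\simeq\PP^1\times\PP^1$ be the
exceptional divisor, and put $\nu=\ord_ED$. The strict transform of the preimage
of a general line through $p$ meets $E$ twice, so $2\nu\le2n$. The strict
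transform $\tilde D$ cuts on $E$ a divisor of bidegree $(\nu,\nu)$. By lemma
\ref{lines}, (i), and inversion of adjunction, $E+\frac1n\tilde D$ is log
canonical near $E$. The log pullback of $\frac1nD$ is the smaller divisor
$(\frac\nu n-1)E+\frac1n\tilde D$.

(iii) The cycle $M_1\cdot M_2$ has $\xi$-degree $2c^2\le2n^2$. Since $\xi$ is
ample and free, all its multiplicities are at most $2n^2$. By proposition
\ref{known}, (iii), a noncanonical center has codimension 2 and $\xi$-degree 1.
It then maps isomorphically onto a linear space, say $y_0=y_1=0$, and so
$f=g^2+y_0g_0+y_1g_1$. The branch divisor is singular at the common zeros of
$g,g_0,g_1,y_0,y_1$, and these exist because $d\ge5$. This is a
contradiction. \qed

\medskip

Let $T$ be a smooth variety, $h=(h_0:\dots:h_r):T\to\PP^r$ a morphism, and
$\Lambda=h^*{\mc O}(1)$. Assume that
\begin{equation}
\label{bigd}
\binom{d-3}{2}-d>r,\qquad d\ge8.
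\end{equation}
Choose a form $\Phi(y_1,\dots,y_d,u_0,\dots,u_r)$ of degree $2d+2$ with rational
coefficients such that the form $\Phi(y_1,\dots,y_d,y_0u)$ in $y_0,\dots,y_d$ is
regular for all $u\in\PP^r$, and defines a smooth hypersurface when $u$ is the
image of the generic point of $T$. A general $\Phi$ has these properties.
Indeed, for fixed $u$ this substitution is a surjective linear map between the
spaces of forms, and the irregular forms have codimension greater than $r$.

Consider the $\PP^d$-bundle over $T$ whose tautological class $\xi$ has direct
image ${\mc O}^{\oplus d}\oplus{\mc O}(\Lambda)$. Its coordinates
$y_1,\dots,y_d$ are sections of $\xi$, and $y_0$ is a section of $\xi-\Lambda$.
Let $\pi:X_T\to T$ be its double cover
\begin{equation}
\label{XT}
w^2=\Phi(y_1,\dots,y_d,\,y_0h_0,\dots,y_0h_r),
\end{equation}
where $w$ is a section of $(d+1)\xi$. The morphism $\pi$ is flat, and lemma
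\ref{double} applies to all its geometric fibers. So $X_T$ is normal and
Gorenstein, every vertical prime divisor is pulled back from $T$, and
\begin{equation}
\label{classes}
\Cl X_T=\ZA\xi\oplus\pi^*\Pic T,\qquad K_{X_T}\sim\pi^*(K_T+\Lambda).
\end{equation}
The divisor $E_0=\{y_0=0\}\sim\xi-\pi^*\Lambda$ is prime. The construction
commutes with birational base change. So the birational class of $X_T$ depends
only on $\Phi$ and on $h$ as a rational map.

\begin{lemma}
\label{descent}
Let $T$ be projective and ${\mc M}$ a mobile system on $X_T$, of class $c\xi$ on
the generic fiber. After replacing $T$ by a higher smooth projective model, and
${\mc M}$ by its strict transform, we have:

\noindent (i) ${\mc M}\sim cE_0+\pi^*{\mc B}$ for a free system ${\mc B}$
on $T$;

\noindent (ii) the pair $(X_T,\frac1n{\mc M})$ is canonical for every integer
$n\ge\max(c,1)$.
\end{lemma}
\noindent{\sc Proof.} Write ${\mc M}\sim c\xi+\pi^*B_0$. Every section in
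${\mc M}$ has a unique expansion
$$
\sigma=\sum_\mu\sigma_\mu\,\mu\,y_0^{c-\deg\mu},\qquad
\sigma_\mu\in H^0(T,B_0+(c-\deg\mu)\Lambda).
$$
Here $\mu$ runs over the monomials in $y_1,\dots,y_d,w$ of weighted degree at
most $c$ that are not divisible by $w^2$. Pass to a model of $T$ on which the
ideal generated by all the $\sigma_\mu$ is invertible, and divide by its
generator. Now the $\sigma_\mu$ have no common zeros, so the base locus contains
no fiber of $\pi$. In particular, the new system is mobile, and it is the strict
transform of the old one. The products of the $\sigma_\mu$ with the monomials of
degree $\deg\mu$ in $h_0,\dots,h_r$ span a free system
${\mc B}\subset|B_0+c\Lambda|$. This proves (i).

For (ii), we may assume the ground field algebraically closed. If the center of
a divisor $E$ dominates $T$, apply lemma \ref{double}, (iii), to the geometric
generic fiber. Otherwise, let $o$ be a smooth point of the image of the center.
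Choose local coordinates $t_1,\dots,t_j$ at $o$ such that $t_1$ vanishes on this
image. Choose $D\in{\mc M}$ not containing $G=\pi^{-1}(o)$. By lemma
\ref{double}, (ii), the pair $(G,\frac1nD|_G)$ is log canonical. The subvarieties
$\pi^{-1}\{t_1=\dots=t_i=0\}$ are normal and Gorenstein near $G$. Applying
inversion of adjunction along this chain, we see that
$(X_T,\frac1nD+\pi^*\{t_1=0\})$ is log canonical near $G$. Hence
$A_{X_T}(E)-\frac1n\ord_ED\ge\ord_Et_1\ge1$. \qed

\medskip

\noindent{\sc Proof of theorem \ref{fano_th}.} Let $h_0,\dots,h_r$ be sections
of $H$, defined over $k$, that span the system ${\mc L}$ of proposition
\ref{encode}. They need not be independent. They define a morphism
$U\to\PP^r$, where $U=Y\setminus\Sigma$. Choose $d$ satisfying (\ref{bigd}) and
$\Phi$ as above. Put $R=\bigoplus_jH^0(Y,jH)$ and
$$
F=\Proj R[y_1,\dots,y_d,w]/\bigl(w^2-\Phi(y_1,\dots,y_d,h_0,\dots,h_r)\bigr),
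$$
where $\deg y_i=1$ and $\deg w=d+1$. This is a flat double cover of a cone over
$Y$ with vertex $\PP^{d-1}$. Let $H_F$ be the ample Cartier class ${\mc O}(1)$.

Remove from $F$ the preimage of the vertex and the points over $\Sigma$. These
sets have codimension at least 2, and what remains is $X_U\setminus E_0$. The
Segre ring $R$ is Cohen--Macaulay, hence so is $F$. It follows that $F$ is a
normal variety. On $X_U\setminus E_0$ we have $H_F\sim\xi\sim\pi^*H$. So
(\ref{classes}) gives $\Cl F=\ZA H_F$ and $K_F\sim-H_F$.

Let ${\mc M}\subset|nH_F|$, $n\ge1$, be mobile. Take a resolution $T\to Y$ of
${\mc L}$, so that $\Lambda$ is the class of ${\mc L}_T$. Apply lemma
\ref{descent} to the strict transform of ${\mc M}$ on $X=X_T$. Then
\begin{equation}
\label{degrees}
c\le n\qquad\text{and}\qquad{\mc B}_Y\subset|nH|.
\end{equation}
Indeed, the generic fiber of $\pi$ maps to $F$ by a morphism under which $H_F$
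pulls back to $\xi$, and this gives $c\le n$. The second claim follows by
restricting the relation ${\mc M}_X\sim cE_0+\pi^*{\mc B}$ to the part of
$X\setminus E_0$ lying over the open subset of $U$ where $T\to Y$ is an
isomorphism. The complement of this part in $F$ has codimension at least 2.

Let $0<\lambda\le\frac1n$. We claim that
\begin{equation}
\label{transfer}
\text{if $(Y,{\mc L}+\lambda{\mc B}_Y)$ is canonical, then so is
$(F,\lambda{\mc M})$.}
\end{equation}
Put $\lambda'=1-\lambda n$. Let ${\mc H}\subset|H_F|$ be the mobile system given
by $H^0(Y,H)$. Its strict transform on $X$ is the free system pulled back
from $Y$. We have
$$
K_X+\lambda{\mc M}_X+\lambda'{\mc H}_X\sim_{\QA}
\lambda cE_0+\pi^*(K_T+\Lambda+\lambda{\mc B}+\lambda'H).
$$
Since $K_Y+{\mc L}+\lambda{\mc B}_Y+\lambda'H\sim_{\QA}0$, the class in
parentheses is effective by proposition \ref{known}, (i). The pair on the left
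is canonical by lemma \ref{descent}, (ii). So its adjoint class remains
effective on every common resolution of $X$ and $F$. But
$K_F+\lambda{\mc M}+\lambda'{\mc H}\sim_{\QA}0$. Applying proposition
\ref{known}, (i), once more, we get (\ref{transfer}).

Let $E$ be an exceptional divisor over $F$, and choose a mobile system ${\mc M}$
through its center. By proposition \ref{encode}, (i), and (\ref{transfer}), we
have $A_F(E)\ge1+\lambda\ord_E{\mc M}>1$ for small $\lambda$. Thus $F$ is
terminal, and it is a Fano variety.

If $Z(k)=\emptyset$, then $(F,\frac1n{\mc M})$ is always canonical, by
proposition \ref{encode}, (ii), and (\ref{transfer}). So $F$ is superrigid.

Suppose $Z(k)\ne\emptyset$. Then ${\mc L}$ has a base point in
$Y(k)=\PP^1(k')$. Choose the coordinate on $\PP^1_{k'}$ so that this point is
$\infty$, and let $\AF^N_k\subset Y$ be the Weil restriction of the affine line.
Over $\bar k$, the sections of $H$ are the polynomials of degree at most 1 in
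each of the linear coordinates $x_1,\dots,x_N$. Those that vanish at $\infty$ do
not contain the monomial $x_1\cdots x_N$. Hence all the $h_j$ are polynomials of
degree at most $N-1$.

Let $\tau$ be a nonzero linear function on $\AF^N_k$. Choose $T$ so that it
dominates $\PP^N\supset\AF^N$ and $\tau:T\to\PP^1$ is a morphism. The geometric
generic fiber $T'$ of $\tau$ maps birationally onto a hyperplane $\PP^{N-1}$.
For the preimage $\ell\subset T'$ of a general line,
\begin{equation}
\label{negative}
(K_{T'}+\Lambda)\cdot\ell\le-N+(N-1)<0.
\end{equation}
These curves cover a dense subset of $T'$. So the canonical class
$\pi^*(K_{T'}+\Lambda)$ of the geometric generic fiber of $\tau\circ\pi$ is not
pseudoeffective, and neither is that of its resolution. Proposition \ref{known},
(v), gives a Mori fibration whose base dominates $\PP^1$. \qed

\medskip

\noindent{\sc Proof of theorem \ref{main_th}.} Take $Z=Z_a\subset\PP^m$ from
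proposition \ref{dioph}. Put $k=\CA(s,t)=\CA(\PP^2)$, $N=6m+4$ and
$\theta=s^{1/N}$. The variety $Y$ and the system ${\mc L}$ are defined over
$\QA(s,t)$. A basis $(v_j)$ of ${\mc L}$ over this field can be computed by
elimination and linear algebra. As the spanning set $h_0,\dots,h_r$ we take all
the products
$$
s^\alpha t^\beta v_j,\qquad\alpha,\beta\ge0,\quad\alpha+\beta\le4.
$$
Thus $r<15\cdot2^N$ for all $a$. For every sufficiently large $q$, the number
$d=q-N-2$ therefore satisfies (\ref{bigd}) for all $a$. The conditions on $\Phi$
can be tested by elimination, so we find $\Phi$ by enumeration. Let $F$ be the
resulting Fano variety over $k$.

The complex field $k(Y)$ is purely transcendental of degree $N+2$. Let $T$ be a
smooth complex projective model of it with a morphism $\rho:T\to\PP^2$, such
that the generic fiber $T_k$ dominates $Y$ and the map given by $(v_j)$ is a
morphism on $T$. Let $\Lambda_0$ be the free class that defines this morphism,
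and $L$ the pullback of a line by $\rho$. Then $h$ is a morphism on $T$, and
$$
\Lambda\sim\Lambda_0+4L.
$$
The variety $X=X_T$ has dimension $q$, and its generic fiber over $\PP^2$ is
birational to $F$. It is rationally connected by \cite{Zha} and \cite{GHS}.
Formula (\ref{XT}) with $y_0=1$ is an explicit equation over $\QA$ for its
birational class.

\smallskip
{\it The case $a\in\Omega$.} The function $\tau$ from the previous proof,
together with $\rho$, defines a rational map from $X$ to $\PP^2\times\PP^1$. By
(\ref{negative}), the canonical class of a resolution of its geometric generic
fiber is not pseudoeffective. So $X$ is birational to a Mori fibration with base
of dimension at least 3.

\smallskip
{\it The case $a\notin\Omega$.} Fix a birational map from $X$ to a Mori
fibration $\phi:V\to S$. We show that the subfields $\CA(S)$ and $k$ of $\CA(X)$
coincide.

Take a very ample system ${\mc M}=|-n'K_V+\phi^*A|$, where $n'>0$ and $A$ is
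ample on $S$ (zero if $S$ is a point). It spans over $k$ a mobile subsystem of
$|nH_F|$ for some $n\ge1$. Apply lemma \ref{descent} over $\CA$ to ${\mc M}_X$.
Restricting to the generic fiber over $\PP^2$, we obtain (\ref{degrees}) as
before. Since $Z(k)=\emptyset$, propositions \ref{encode}, (ii), and
\ref{known}, (i), show that $K_T+\Lambda_0+\frac1n{\mc B}$ is effective on $T_k$
up to $\QA$-linear equivalence. By proposition \ref{known}, (vi), the class
$K_T+3L+\Lambda_0+\frac1n{\mc B}$ is pseudoeffective. Hence so is
$$
K_X+\tfrac1n{\mc M}_X-L\sim_{\QA}
\tfrac cnE_0+\pi^*\bigl(K_T+\Lambda_0+3L+\tfrac1n{\mc B}\bigr).
$$
Let $W$ be a common resolution of $X$ and $V$ whose generic fiber $W_k$
dominates $F$. The pair $(X,\frac1n{\mc M}_X)$ is canonical, so
\begin{equation}
\label{pseff}
K_W+\tfrac1n{\mc M}_W-L\quad\text{is pseudoeffective.}
\end{equation}
On the other hand, $V$ is terminal and ${\mc M}$ is free. Writing $A_W$ for the
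pullback of $A$, we have
\begin{equation}
\label{other}
K_W+\tfrac1{n'}{\mc M}_W\sim_{\QA}\tfrac1{n'}A_W+(\text{an effective divisor}).
\end{equation}
Restrict (\ref{other}) to $W_k$ and push it forward to $F$. We see that
$(\frac n{n'}-1)H_F$ is effective, so $n\ge n'$.

Let $\Gamma$ be a general complete intersection curve in a general fiber of
$\phi$. It lies in the locus over which $W\to V$ is an isomorphism, and such
curves cover a dense subset of $W$. By (\ref{pseff}),
$$
\Bigl(1-\frac{n'}n\Bigr)K_V\cdot\Gamma\ge L\cdot\Gamma\ge0.
$$
As $K_V\cdot\Gamma<0$, we get $n=n'$ and $L\cdot\Gamma=0$. The second equality
means that the map to $\PP^2$ is constant on a general fiber of $\phi$. Thus
$k\subset\CA(S)$. Conversely, by (\ref{other}), every element of $\CA(S)$ is a
ratio of two sections of a multiple of $K_W+\frac1n{\mc M}_W$. The pushforward
of this class to $F$ is trivial, so the ratio lies in $H^0(F,{\mc O}_F)=k$.
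Hence $\CA(S)=k$.

The generic fiber of $\phi$ is therefore a Fano variety over $k$, with a
birational map to $F$. By theorem \ref{fano_th}, this map is an isomorphism.
This holds for every birational map from $X$ to a Mori fibration. So every Mori
fibration birational to $X$ is superrigid.

\smallskip
{\it Choice of the model.} By the two cases above, any Mori fibration over a
surface that is birational to $X$ can serve as $V_a\to S_a$. Such a fibration
exists over $\overline{\QA}$. Indeed, by the proof of theorem \ref{fano_th}, $F$
is also a Fano variety over $\overline{\QA}(s,t)$. Extend it to a normal
projective variety $X_0$ over $\PP^2$. Run the minimal model program on a
resolution, first over $X_0$ and then over $\PP^2$ (\cite{BCHM}). After the
first program the generic fiber is $F$, as $F$ is terminal and $\QA$-factorial.
The second program does not change it, as $F$ has Picard number 1. So the final
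base is birational to $\PP^2$.

It remains to find such a fibration by an algorithm. Enumerate over
$\overline{\QA}$ all collections consisting of a morphism $\phi:V\to S$ from a
projective variety onto a surface, a birational map between $X$ and $V$, a
resolution $W\to V$, and a projective embedding of $V$ by a Cartier divisor
$-jK_V+\phi^*A$ with $j>0$. These data can be verified by elimination. So can
normality of $V$ and $S$, connectedness of the fibers, and positivity of the
discrepancies.

Suppose that these tests are passed. Then $V$ has rational singularities and is
rationally connected, and $R^i\phi_*{\mc O}_V=0$ for $i>0$ by the vanishing
theorem. So ${\mc O}_V$ and ${\mc O}_S$ have no higher cohomology, and the
Picard numbers of $W$, $V$ and $S$ are their second Betti numbers. Let $e$ be
the number of exceptional divisors of $W\to V$. The two remaining conditions,
$\QA$-factoriality and relative Picard number 1, now read
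$$
b_2(V)=b_2(W)-e,\qquad b_2(V)=b_2(S)+1.
$$
They are the same over $\overline{\QA}$ and over $\CA$, and Betti numbers are
computable by triangulation (\cite{BPR}). The enumeration stops, because the
required fibration exists. \qed

\section{Remarks.}

\noindent{\bf 1. Fano varieties over $\QA$.} The construction in theorem
\ref{fano_th} is effective for $k=\QA$ and $k'=\QA(2^{1/N})$. Moreover,
Hilbert's tenth problem over $\QA$ reduces to its projective version, by an
argument of R.Robinson (see \cite{Sm}). Namely, let $f(x_1,\dots,x_n)$ be a
polynomial and $\tilde f(x_0,\dots,x_n)$ its homogenization. Then $f$ has a
rational zero iff the system
$$
\tilde f=0,\qquad u^2-2v^2=x_0^2,\qquad
x_1^2+\dots+x_n^2+b_1^2+\dots+b_4^2=u^2
$$
has a nonzero rational solution. Indeed, $x_0=0$ forces all the unknowns to
vanish. For $x_0=1$ the last two equations are solvable for any
$x_1,\dots,x_n$, by Pell's equation and the four squares theorem. A Veronese
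embedding turns the system into an intersection of quadrics. We conclude:
\begin{center}
{\it an algorithm for rigidity, or for superrigidity, of Fano varieties over
$\QA$ would decide whether a polynomial has a rational zero.}
\end{center}
According to the recent preprint \cite{OAI}, the latter problem is undecidable.
Theorem \ref{main_th} does not depend on that result.

\medskip
\noindent{\bf 2. Rigid fibrations whose rigidity cannot be proved.} Let
$\Omega$ be nonrecursive, and fix a recursively axiomatized theory that proves
no false statement of the form ``$V_a/S_a$ is rigid''. The integers $a$ for
which it proves this statement form a recursively enumerable subset of
$\ZA\setminus\Omega$, hence a proper subset. So some $V_a/S_a$ is superrigid,
although the theory does not prove that it is rigid.

\medskip
\noindent{\bf 3. The range of the method.} The dimension in theorem
\ref{main_th} depends on the size of a Diophantine definition of $\Omega$. It is
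very large, and we have not tried to estimate it. The generic fibers of our
examples are singular. The theorem says nothing about threefolds, about smooth
Mori fibrations, or about complex Fano varieties, and effective criteria may
well exist for these classes.

\end{document}
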